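# Large Two-Shock Waves and the Landau Law of Decay in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ginsberg and Rodnianski proved that, for irrotational compressible flow in three dimensions, small perturbations of a spherical $N$-wave lead to global solutions with two shocks. We remove the assumption of closeness to an $N$-wave, and we also treat two dimensions. Any nondegenerate profile whose Burgers evolution keeps two shocks for all time is globally stable, whatever its size and angular dependence. The limiting $N$-wave is always symmetric, and we determine the positions of its shocks beyond leading order.

## 1. Introduction

An irrotational isentropic gas in $\mathbb R^d$, $d\in\{2,3\}$, has velocity $v=\nabla\Phi$ and density $\rho$, where
$$\partial_\alpha H^\alpha(\partial\Phi)=0,\qquad H=(\rho,\rho\nabla\Phi),\qquad \int_1^\rho\frac{P'(\varrho)}{\varrho}\,d\varrho=-\partial_t\Phi-\tfrac12|\nabla\Phi|^2. \tag{1.1}$$
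The pressure $P$ is smooth and convex, with $P'(1)=1$. Across a shock we impose the Rankine–Hugoniot conditions of potential flow,
$$[\Phi]=0,\qquad G:=[H^\alpha]\,[\partial_\alpha\Phi]=0. \tag{1.2}$$

Landau [La] predicted that a weak localized disturbance ends as an $N$-wave, a linear velocity profile between two shocks. For $d=3$ the shocks should be about $(\log t)^{1/2}$ apart and have strength $t^{-1}(\log t)^{-1/2}$. For $d=2$ the corresponding rates are $t^{1/4}$ and $t^{-3/4}$. To see where they come from, put
$$r=|x|,\quad \omega=\frac xr,\quad u=t-r,\quad \kappa=\frac{d-1}2,\quad \mathfrak g=1+\frac{P''(1)}2,\quad \psi=\mathfrak g\,r^\kappa\Phi,$$
and let $ds=t^{-\kappa}dt$. Near the sound cone, (1.1) reduces to leading order to the potential form of Burgers' equation,
$$\psi_s+\tfrac12\psi_u^2=0. \tag{1.3}$$
Its compactly supported solutions spread at the rate $\sqrt s$ [Ho].

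Ginsberg and Rodnianski [GR] proved the first stability theorem in this setting. They take $d=3$ and data, posed at a late time, close to the $N$-wave $\psi_u=u/s$, with shocks close to $u=\pm\,\mathrm{const}\cdot\sqrt s$. They show that the solution keeps exactly two shocks for all time. These lie at $r=t+(r^R_\infty(\omega)+o(1))\sqrt{\log t}$ and $r=t-(r^L_\infty(\omega)+o(1))\sqrt{\log t}$.

Here is a rough version of our results, Theorems 3.1 and 3.2.

**Theorem 1.1.** *Let $d\in\{2,3\}$. Let $F$ be any compactly supported profile whose evolution under (1.3) has exactly two shocks for all time, and which has a unique, negative, nondegenerate minimum in each direction. Then shock front data close to $F$ at a late time lead to a global solution of (1.1)–(1.2) with exactly two shocks, $r=r_L(t,\omega)<r_R(t,\omega)$. It stays close to the Burgers evolution of $F$ uniformly in time.*

*Moreover, there are functions $m(\omega)>0$ and $r_*(\omega)$ such that for $d=3$*
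$$r_{R},\,r_L=t\pm\sqrt{2m\log t}+r_*+O\big((\log\log t)^{-1/2}\big), \tag{1.4}$$
*and for $d=2$, with $M=\int(\rho-1)\,dx$ the initial excess mass,*
$$\begin{aligned}r_R&=t+2\sqrt m\,t^{1/4}+O(t^{\frac18-\frac1{800}}),\\ r_L&=t-2\sqrt m\,t^{1/4}+\frac{\mathfrak gM}{4\pi m^{3/4}}\,t^{1/8}+O(t^{\frac18-\frac1{800}}).\end{aligned} \tag{1.5}$$

This goes beyond [GR] in three ways.

* The profile need not be near an $N$-wave. The offsets of the initial shocks from the sound cone can be any two ordered smooth functions of $\omega$.
* The two-dimensional case, proposed as a further problem in [GR], is included.
* The limits $r^L_\infty$ and $r^R_\infty$ coincide, and the remainder $o(\sqrt{\log t})$ is replaced by $r_*+o(1)$. The equality reflects the classical balance between compression and rarefaction in a spherical wave [LL].

### 1.1. Strategy of the proof

Let $B$ be the left side of (1.3), multiplied by $t^{1-\kappa}$. The equation gives $\partial_uB=O(1/t)$, and the jump conditions give $[B]=O(\sqrt s/t)$. We use these two facts twice.

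At top order they provide the boundary condition for an energy estimate. We let the energy grow like $t^{C_0}$, and the essential point is that $C_0$ does not depend on the number of derivatives. By interpolation, a few derivatives beyond those in the bootstrap assumption then cost only a small power of $t$.

At low order they show that $B$ decays like a power of $t$. Sharp bounds follow by integration along the characteristics of (1.3). The quadratic term in the boundary condition, which restricts the multipliers in [GR], is never treated as a top-order error.

### 1.2. Further background and related results

Combining a growing energy with Hörmander's asymptotic equation [Hö] follows Lindblad's treatment of smooth solutions [Li]. We also use Klainerman's vector fields [K], Alinhac's ghost weight [A] and Morawetz's conformal identity [Mo]. Two devices come from [GR]: commuting with a field of size $s\partial_u$ between the shocks, and using a multiplier that leaves the domain through the timelike side of each shock.

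The local theory is due to Majda and Thomann [MT]. Long-time results for planar fronts and for shocks driven by a piston are in [Go] and [LWY]. Shock formation from small data is established in [C1, KWYY], and shock development in [C2]. Global smooth radial solutions with $1/r$ density tails are constructed in [ASY].

### 1.3. Further developments

We do not prove Landau's full prediction, which starts from smooth data and would require following the formation and merging of shocks. As in [GR], the two shocks are present initially. Our data are piecewise $C^\infty$, and the number of derivatives in which smallness is required is large and depends on $F$.

## 2. Notation and definitions

### 2.1. The scales

The initial time $t_0$ is large. If $d=3$, fix any $s_0\in[1,\log t_0]$ and let $s=s_0+\log(t/t_0)$. If $d=2$, let $s=2\sqrt t$ and $s_0=2\sqrt{t_0}$. Put
$$\ell=\sqrt s,\quad T=t^\kappa s,\quad \tau=\log(s/s_0),\quad y=u/\ell,\quad \epsilon=\ell/T,\quad \nu=\ell/t.$$
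Thus $\ell$ is the width of the wave and $\epsilon=t^{-\kappa}/\ell$ is its strength. We have
$$t\le T\le t\log t,\quad 1\le\ell\le2t^{1/4},\quad \ell'=\epsilon/2,\quad d\tau=dt/T,\quad \epsilon\le\nu\le\epsilon\log t. \tag{2.1}$$
In particular $\nu^2/\epsilon\le\nu\log t$ tends to zero as $t\to\infty$.

The shocks $r=r_A(t,\omega)$, or $y=y_A$, separate spacetime into an inner region $D^L$, a central region $D^C$ and an outer region $D^R$. At a shock, $[f]=f^{\rm in}-f^{\rm out}$, where "in" is the side of smaller $r$.

### 2.2. The commutator fields

Write $\partial_\pm=\partial_t\pm\partial_r$, $\partial_u=-\partial_r$, $\partial_y=\ell\partial_u$ and $\langle y\rangle=(1+y^2)^{1/2}$. A superscript $\top$ denotes the angular part of a vector. The derivative $\partial_\tau$ is taken at fixed $y$, so that $T\partial_+=\partial_\tau-\frac y2\partial_y$.

Let $Z$ range over the rotations $\Omega$, the boosts $\Omega_{0i}$ and the scaling $S$, and set
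$$|f|_k=\sum_{j+|K|\le k}\ell^j|\partial_t^jZ^Kf|.$$
The identities $\partial_t=\partial_++\partial_u$, $S=t\partial_++u\partial_u$ and $\Omega_{0i}=\omega_i(r\partial_+-u\partial_u)+t\nabla^\top_i$ give the following.

* **(a)** For $|u|\le3t/4$, $|f|_k$ is equivalent to the norm defined by the *frame* $t\partial_+,\ \langle y\rangle\partial_y,\ \Omega$. It is also equivalent to the size of the $k$-jet of $f$ in the coordinates $(\log t,\operatorname{arsinh}y,\omega)$.
* **(b)** For $|u|\ge t/4$, $|f|_k\sim\sum_{i\le k}(t+r)^i|\partial^if|$.
* **(c)** For $|u|\gtrsim\ell$, $|f|_k\sim\sum_{|K|\le k}|Z^Kf|$.
* **(d)** Everywhere, $|\partial f|_k\lesssim(\ell\langle y\rangle)^{-1}|f|_{k+1}$.

A *symbol* is a function for which each $|\cdot|_k$ is bounded uniformly in $t_0$. Examples in the region (a) are $t/T$, $\nu$ and $u/t$.

### 2.3. Two-shock profiles

For a compactly supported Lipschitz function $F(z,\omega)$ on $\mathbb R\times\mathbb S^{d-1}$, the entropy solution of $\Psi_\sigma+\frac12\Psi_z^2=0$ with $\Psi|_{\sigma=1}=F$ is
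$$\Psi(\sigma,z,\omega)=\min_\zeta\Big(F(\zeta,\omega)+\frac{(z-\zeta)^2}{2(\sigma-1)}\Big). \tag{2.2}$$

**Definition 2.1.** $F$ is a *two-shock profile* if:

1. For $\sigma\ge1$, $\Psi$ is smooth up to the boundary in the three regions cut out by two smooth graphs $z_R(\sigma,\omega)<z_L(\sigma,\omega)$, and $\Psi_z$ jumps strictly downward across each.
2. For each $\omega$, the minimum $-m_F(\omega)$ of $F(\cdot,\omega)$ is negative and is attained at a single point, where $F_{zz}>0$.

For example, take $F=\min(0,F_0)$, where $F_0$ is smooth, $\partial_z^2F_0>0$, $F_0\to\infty$ as $|z|\to\infty$, and $\min_zF_0<0$. This is a two-shock profile, since (2.2) commutes with minima and preserves these properties of $F_0$. The choice $F_0=(z-z_R(\omega))(z-z_L(\omega))$ realizes any pair of initial shocks.

We set $\sigma=s/s_0$ and $z=u/\sqrt{s_0}$, so that $y=z/\sqrt\sigma$ and
$$\Psi_\tau-\tfrac y2\Psi_y+\tfrac12\Psi_y^2=0. \tag{2.3}$$
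Denote the shocks of $\Psi$ by $y=\bar y_A(\tau,\omega)$.

**Lemma 2.2.** *There are $c_*,\tau_1>0$ with the following properties.*

1. *The $\bar y_A$ are bounded, $\bar y_L-\bar y_R\ge3c_*$, and $\Psi=0$ for large $|y|$.*
2. *The pieces $\Psi^A$ extend smoothly a distance $c_*$ in $y$ beyond the shocks, with all derivatives in $(\tau,y,\omega)$ bounded. Within $c_*$ of each shock, $\Psi_y^{\rm in}-\Psi_y^{\rm out}\le-c_*$.*
3. *$\Psi^C-(y^2/2-m_F)$ and its derivatives are $O(e^{-\tau/2})$.*
4. *For $\tau\ge\tau_1$, the extension $\Psi^C$ solves (2.3), $\Psi^L=\Psi^R=0$, and $\bar y_L,-\bar y_R\ge2c_*$.*

*Proof.* On bounded $\tau$-intervals, use compactness and any smooth extension.

The minimum of $F$ cannot lie at a downward jump of $F_z$, so $F$ is smooth near it. Let $F$ be supported in $|z|\le R$ and put $\varsigma=e^{-\tau/2}$. The function minimized in (2.2) is $F+(y-\varsigma\zeta)^2/(2-2\varsigma^2)$. For bounded $y$ and small $\varsigma$, the implicit function theorem shows that its minimum over $|\zeta|\le R$ is a smooth function $\Psi^C$ of $(\varsigma,y,\omega)$. This function solves (2.3) and equals $y^2/2-m_F$ at $\varsigma=0$.

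The minimum over $|\zeta|\ge R$ is nonnegative and vanishes for $|y|\ge\varsigma R$. Hence $\Psi=\min(0,\Psi^C)$ for large $\tau$, and the claims follow. ∎

The reference potentials are $\bar\Phi^A=\mathfrak g^{-1}r^{-\kappa}\Psi^A$.

### 2.4. Shock front data and the local theory

*Shock front data* consist of two disjoint smooth graphs over the sphere and Cauchy data $(\Phi,\partial_t\Phi)$ at $t=t_0$. The Cauchy data are smooth up to the boundary in the three regions, with $[\Phi]=0$ and $[\partial_r\Phi]\ne0$. Equation (1.1) determines the Taylor series in time of each piece $\Phi^A$, and $[\Phi]=0$ then determines those of the $r_A$. We require the usual compatibility conditions: $G$ vanishes to infinite order along these formal shocks.

The *Lax condition* says that each shock is spacelike for the acoustical metric on its outer side and timelike for the one on its inner side.

Like [GR], we rely on the local theory of [MT]. See also [LZ] for the fact that the Lax condition implies uniform stability, and [Me] for continuation and propagation of regularity. We use it in the following form.

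> Shock front data satisfying the Lax condition have a unique piecewise smooth local solution. There is an integer $k_0$ such that a solution on $[t_0,t_1)$ continues past $t_1$ provided that $\rho$ stays near $1$, the $C^{k_0}$ norms of the $\Phi^A$ and $r_A$ stay bounded, and the jumps, the margins in the Lax condition and the distance between the shocks stay bounded below.

## 3. The main theorem

**Theorem 3.1.** *Let $d\in\{2,3\}$ and let $F$ be a two-shock profile. There are an integer $n$ and constants $\eta_*,C>0$, depending only on $F$ and $P$, such that the following holds with $N=2n-2$. Suppose that $\eta:=\delta+t_0^{-1/10}\le\eta_*$ and that shock front data at $t=t_0$ satisfy*
$$|y_A-\bar y_A|\le\delta,\qquad |\Phi^A-\bar\Phi^A|_{N+1}\le\delta\,t_0^{-\kappa}(1+r/t_0)^{-4}. \tag{3.1}$$
*Then the solution exists for all $t\ge t_0$. It is smooth up to the boundary in each of the three regions, both shocks satisfy the Lax condition, and*
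$$\mathcal N(t):=\sup|y_A-\bar y_A|+\sup\,(t+r)^\kappa|\Phi^A-\bar\Phi^A|_n\le C\eta. \tag{3.2}$$
*The suprema are over both shocks and all three regions at time $t$.*

**Theorem 3.2** (The asymptotic behavior of the shocks). *For each such solution there are continuous functions $m>0$ and $r_*$ on $\mathbb S^{d-1}$, with $|m-m_F|\le C\eta$, for which (1.4) or (1.5) holds uniformly in $\omega$. Moreover*
$$v=\frac{r-t-r_*}{\mathfrak g\,t^\kappa s}\,\omega+O(t^{-\kappa}s^{-3/2})\ \text{ in }D^C,\qquad v=O(t^{-\kappa}s^{-2/3})\ \text{ in }D^L\cup D^R. \tag{3.3}$$
*In particular, on both shocks*
$$|[v]|=(1+o(1))\frac{\sqrt{2m}}{\mathfrak g\,t\sqrt{\log t}}\quad(d=3),\qquad |[v]|=(1+o(1))\frac{\sqrt m}{\mathfrak g\,t^{3/4}}\quad(d=2).$$
*The constants in the remainders may depend on the solution.*

Appendix A constructs data satisfying (3.1) for every $F$.

*Remark.* The model wave of [GR] corresponds to $d=3$, $s_0=\log t_0$ and $F=\min(0,(z^2-\xi^2)/2)$. The additive constant makes the potential continuous. Their weighted energies, taken at sufficiently high order, control the norm in (3.1) by Sobolev embedding and integration from the shocks. Unlike those energies, (3.1) requires no decay of the perturbation between the inner shock and the origin.

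Theorem 3.1 reduces to the following statement, proved in Sections 4–6.

**Proposition 3.3.** *Let $n$ be large and $\eta$ sufficiently small. If a solution with data as in (3.1) satisfies*
$$\mathcal N(t)\le\eta^{1/2}\quad\text{on }[t_0,t_1), \tag{3.4}$$
*then $\mathcal N(t)\le C\eta$ there, with $C$ independent of $t_0$, $t_1$ and $\eta$.*

*Proof of Theorem 3.1.* Take $n\ge\max(k_0,400)$ large enough for the proposition. Lemma 4.2 below gives the Lax condition, initially and wherever (3.4) holds. With Lemma 2.2, it shows that (3.4) implies the continuation criterion.

The function $\mathcal N$ is continuous. Indeed, on a bounded time interval, the classical local theory on balls of radius $r/2$, rescaled to unit size, gives $|\Phi|_n=O(r^{-4})$ as $r\to\infty$. Since $\mathcal N(t_0)\le2\delta$ and $C\eta<\eta^{1/2}$, the theorem follows by continuity. ∎

In Sections 4–6 we assume (3.4). We write $C_0$ for constants depending only on $F$ and $P$. Other constants may also depend on $n$. The notation $o(1)$ means a quantity tending to zero with $\eta$, uniformly in $t$, for fixed $n$.

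## 4. Basic consequences of the bootstrap assumption

By (3.4) and Lemma 2.2,
$$(t+r)^\kappa|\Phi|_n\lesssim1,\qquad|\partial\Phi|_{n-1}\lesssim\epsilon\langle y\rangle^{-1},\qquad[\psi_y]\le-c_*/2. \tag{4.1}$$
For at most two derivatives of $\Phi$, the constants are of type $C_0$.

Every monomial below consists of derivatives of $\Phi$ of orders $k_i$ with $\sum(k_i-1)_+\le N+1=2n-1$. At most one factor has order above $n$, so the monomial is bounded linearly in its highest factor. We use this without comment.

For $|u|\le3t/4$ define
$$B=t\partial_+\psi+\tfrac12t^{1-\kappa}\psi_u^2=\frac tT\Big(\psi_\tau-\frac y2\psi_y+\frac12\psi_y^2\Big). \tag{4.2}$$

**Lemma 4.1.** *For $k\le N$ we have*
$$|\partial_uB|_{k-1}\lesssim t^{-1}|\psi|_{k+1}\qquad(k\ge1), \tag{4.3}$$
*and, for the one-sided jets on each shock,*
$$|B^{\rm in}-B^{\rm out}|_k\lesssim\nu\big(|\psi^{\rm in}|_{k+1}+|\psi^{\rm out}|_{k+1}\big). \tag{4.4}$$
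*Consequently, for $k<N$ and fixed $(t,\omega)$,*
$$\sup_{|u|\le t/2}|B|_k\lesssim\sup_{|u|\le t/2}\nu\langle y\rangle|\psi|_{k+1}+\frac1t\int_{|u|\le t/2}|\psi|_{k+2}\,du. \tag{4.5}$$

*Proof.* Write $H=(1-\partial_t\Phi,\nabla\Phi)+Q$. Up to cubic terms,
$$Q^0=\tfrac12(1-P''(1))(\partial_t\Phi)^2-\tfrac12|\nabla\Phi|^2,\qquad Q^i=-\partial_t\Phi\,\partial_i\Phi.$$
The difference $\mathfrak gr^\kappa\partial\Phi-\psi_u\partial u$ is $t^{-1}$ times a combination of $\psi$, $t\partial_+\psi$ and $\Omega\psi$. Hence $Q^u=Q^0-\omega_iQ^i$ satisfies
$$\mathfrak gr^\kappa Q^u=-t^{-\kappa}\psi_u^2+\frac{t^{-\kappa-1}}{\ell\langle y\rangle}\,\mathcal Q.$$
Here $\mathcal Q$ is a smooth function of symbols, of $\psi$ and of its first frame derivatives, and it vanishes for $\psi\equiv0$. With $\Box=-\partial_t^2+\Delta$, we also have
$$\begin{aligned}\mathfrak gr^\kappa\Box\Phi&=-2\partial_u\partial_+\psi-\partial_+^2\psi+r^{-2}(\Delta_\omega+\kappa-\kappa^2)\psi,\\ \partial_\alpha Q^\alpha&=\partial_uQ^u+\partial_+Q^0+\nabla_i^\top Q^i.\end{aligned}$$
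Since $t^{-\kappa-1}\ell^{-2}\le t^{-2}$, equation (1.1) takes the form
$$\partial_uB=t^{-1}\mathcal F[\psi]. \tag{4.6}$$
The function $\mathcal F$ is like $\mathcal Q$, but also depends affinely on second frame derivatives. This gives (4.3).

On a shock, $[\psi]=0$ gives
$$\begin{aligned}\mathfrak g^2r^{2\kappa}G={}&-2[\partial_+\psi][\psi_u]-[\partial_+\psi]^2+|[\nabla^\top\psi]|^2\\&+\mathfrak gr^\kappa\big([Q^u][\psi_u]+[Q^0][\partial_+\psi]+[Q^i][\nabla_i^\top\psi]\big).\end{aligned}$$
Multiply by $-t/(2[\psi_u])=O(t\ell)$. Then $G=0$ becomes
$$[B]=\nu\,\mathcal G[\psi], \tag{4.7}$$
where $\mathcal G$ is a smooth function of symbols and of the first frame jets on the two sides.

Put $\Pi_k=|\psi^{\rm in}|_k+|\psi^{\rm out}|_k$, so that $\Pi_1\gtrsim1$, and let $x'=(\log t,\omega)$. Differentiating $\partial_{x'}y_A=-[\partial_{x'}\psi]/[\psi_y]$ gives $|\partial^k_{x'}y_A|\lesssim\Pi_k$ for $k\ge1$.

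By (4.3), any derivative of $B^{\rm in}-B^{\rm out}$ of order $k$ containing a $\partial_y$ is $O(\nu\Pi_{k+1})$. Now differentiate (4.7) $k$ times along the shock. The left side is $\partial^k_{x'}(B^{\rm in}-B^{\rm out})$ plus terms containing a $\partial_y$, multiplied by derivatives of $y_A$. Those terms and the right side are $O(\nu\Pi_{k+1})$. This proves (4.4).

For (4.5), frame derivatives containing $\langle y\rangle\partial_y$ are bounded directly by (4.3). The others commute with $\partial_u$. For them we integrate (4.3) from $u=-t/2$ and add the two jumps. ∎

Let $c=\sqrt{P'(\rho)}$, $v_r=v\cdot\omega$, and
$$\mathcal L=\partial_\tau+(\psi_y-\tfrac y2)\partial_y=T\big(\partial_t+(1-\epsilon\psi_y)\partial_r\big).$$

**Lemma 4.2.** *With $c_0=c_*/8$, on each shock we have $|\nabla^\top r_A|\le C_0\nu$ and*
$$(v_r+c)^{\rm in}-\partial_tr_A\ge c_0\epsilon,\qquad(v_r+c)^{\rm out}-\partial_tr_A\le-c_0\epsilon.$$
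*The Lax condition holds, and backward integral curves of $\mathcal L$ do not leave $D^A$ through a shock.*

*Proof.* The first bound follows from the formula for $\partial_{x'}y_A$. For bounded $y$, Taylor expansion gives
$$|v_r+c-1+\epsilon\psi_y|_1+|v^\top|\lesssim\epsilon\nu. \tag{4.8}$$
By (4.7),
$$\partial_tr_A-1=[\partial_+\psi]/[\psi_u]=-\tfrac\epsilon2(\psi_y^{\rm in}+\psi_y^{\rm out})+O(\nu^2).$$
Now use (4.1) and $\nu^2=o(\epsilon)$. The tilt of the shock changes the normal speeds by only $O(\nu^2)$. ∎

## 5. The energy estimates

The goal of this section is the following bound, whose exponent is independent of $n$.

**Proposition 5.1.** $(t+r)^\kappa|\Phi|_{N-2}\lesssim t^{C_0}$.

Let $U=\partial_t+v\cdot\nabla$ and $g^{\alpha\beta}\xi_\alpha\xi_\beta=-(\xi_0+v^i\xi_i)^2+c^2\sum\xi_i^2$. In each region $\Box_g\Phi=0$, where
$$\Box_g=g^{\alpha\beta}\partial_\alpha\partial_\beta=\Box+h^{\alpha\beta}(\partial\Phi)\partial_\alpha\partial_\beta,\qquad h(0)=0.$$

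### 5.1. The multiplier identity

Define
$$1-\vartheta=\Big(1-\frac{c_0\epsilon}8\Big)\frac{2tr}{t^2+r^2},\qquad X=U+c(1-\vartheta)\partial_r,\qquad W=e^{-\arctan y}.$$
The field $X$ is smooth at the origin, and $\vartheta\sim\epsilon+u^2/(t^2+r^2)$.

Given a function $\phi$, put $\varphi=t^\kappa\phi$ and
$$a=(U+c\partial_r)\varphi,\qquad\underline a=(U-c\partial_r)\varphi,\qquad q^2=c^2|\nabla^\top\varphi|^2+t^{-2}\varphi^2.$$
Then $X\varphi=(1-\frac\vartheta2)a+\frac\vartheta2\underline a$ and $g(d\varphi,d\varphi)=-a\underline a+c^2|\nabla^\top\varphi|^2$. The current
$$J^\alpha=-g^{\alpha\beta}\partial_\beta\varphi\,X\varphi+\tfrac12X^\alpha\big(g(d\varphi,d\varphi)+t^{-2}\varphi^2\big)$$
has components
$$\begin{aligned}e:=J^0&=\tfrac{2-\vartheta}4a^2+\tfrac\vartheta4\underline a^2+\tfrac12q^2,\\ J^r&=(v_r+c)e-\tfrac c2\big((2-\vartheta)a^2+\vartheta q^2\big),\\ J^\top&=e\,v^\top-c^2X\varphi\,\nabla^\top\varphi.\end{aligned} \tag{5.1}$$
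In particular $\vartheta|\partial\varphi|^2\le C_0e$.

**Lemma 5.2.** *In each region,*
$$\partial_\alpha(WJ^\alpha)\le C_0t^{-1}e+C_0\,\ell\langle y\rangle^2(t^\kappa\Box_g\phi)^2. \tag{5.2}$$
*On a shock, the flux $\mathcal J=J^\alpha\partial_\alpha(r-r_A)$ satisfies*
$$\mathcal J\ge\tfrac{c_0}2\epsilon e-2a^2\ \text{ on the inner side},\qquad-\mathcal J\ge\tfrac{c_0}2\epsilon e+\tfrac12a^2\ \text{ on the outer side}. \tag{5.3}$$

*Proof.* All constants in this proof are of type $C_0$. We have $|\partial X|+|\partial g|\lesssim1/t$ and
$$\Box_g\varphi=t^\kappa\Box_g\phi-2\kappa t^{-1}U\varphi+O(t^{-2}|\varphi|).$$
Therefore, up to $O(e/t)$,
$$\begin{aligned}\partial_\alpha J^\alpha={}&-t^\kappa\Box_g\phi\,X\varphi+\frac{2\kappa}tU\varphi\,X\varphi-(\partial_\alpha g^{\alpha\beta})\partial_\beta\varphi\,X\varphi\\&+\tfrac12(Xg^{\alpha\beta})\partial_\alpha\varphi\,\partial_\beta\varphi-g(d\varphi,dX^\gamma)\partial_\gamma\varphi+\tfrac12(\partial_\alpha X^\alpha)\,g(d\varphi,d\varphi).\end{aligned}$$
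For $|u|\ge t/2$ we have $|\partial\varphi|^2\lesssim e$, so all terms but the first are $O(e/t)$.

Let $|u|\le t/2$ and write $X=\partial_++X'$. The second term is $\kappa a\underline a/t+O(e/t)$. The field $\partial_+$ contributes $-\kappa a\underline a/r+O(e/t)$ to the last two terms. The sum of these is $O(e/t)$, since $|u|/t\lesssim\sqrt\vartheta$.

By (4.1), every Cartesian component $f$ of $X'$ or $g$ satisfies
$$|\partial f|\lesssim\frac1{T\langle y\rangle^2}+\frac{\sqrt\vartheta}t,\qquad|(U+c\partial_r)f|+|\nabla^\top f|+|Xf|\lesssim\frac\vartheta t.$$
Insert these bounds, using
$$g(d\varphi,df)=-\tfrac12a\,(U-c\partial_r)f-\tfrac12\underline a\,(U+c\partial_r)f+c^2\nabla^\top\varphi\cdot\nabla^\top f.$$
In all cases we obtain
$$|\partial_\alpha J^\alpha|\lesssim\frac et+\frac{|a||\partial\varphi|}{T\langle y\rangle^2}+t^\kappa|\Box_g\phi|\,(|a|+\vartheta|\underline a|).$$

On the other hand, $J^\alpha\partial_\alpha y=\ell^{-1}(e-J^r)-ye/(2T)$, so (5.1) gives
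$$J^\alpha\partial_\alpha W\le-\frac{Wa^2}{4\ell\langle y\rangle^2}+\frac{C_0e}T.$$
The negative term absorbs the factors of $|a|$ by Cauchy–Schwarz. What remains is bounded by the right side of (5.2), because $\ell T^{-2}|\partial\varphi|^2\lesssim e/T$ and $t\vartheta\lesssim\ell\langle y\rangle^2$.

On a shock,
$$\mathcal J=(v_r+c-\partial_tr_A)e-\tfrac c2\big((2-\vartheta)a^2+\vartheta q^2\big)-J^\top\cdot\nabla^\top r_A.$$
Here $\vartheta=(c_0/8+o(1))\epsilon$, so $\frac c2\vartheta q^2\le\frac{c_0}4\epsilon e$. The last term is bounded in modulus by
$$C_0\nu\big(\epsilon e+q|a|+\vartheta q|\underline a|\big)\le\tfrac14a^2+o(1)\,\epsilon e.$$
Lemma 4.2 now gives (5.3). ∎

### 5.2. The higher-order equations

Let $I=(j,K)$ and $|I|=j+|K|$. With a constant $\lambda\in(0,1)$ to be chosen, set
$$\begin{aligned}\phi_I&=s^j\partial_t^jZ^K\Phi,&w_I&=\lambda^{|K|}\ell^{-j}&&\text{in }D^C,\\ \phi_I&=\partial_t^jZ^K\Phi,&w_I&=\ell(t_0)^j&&\text{in }D^L,\,D^R,\end{aligned}$$
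and
$$e_k=\sum_{|I|\le k}w_I^2e[\phi_I],\qquad a_k^2=\sum_{|I|\le k}w_I^2a[\phi_I]^2.$$

The operators $\Phi\mapsto w_I\phi_I$ with $|I|\le k$ define a norm equivalent to $|\cdot|_k$. In $D^L$ and $D^R$ this holds because $\ell\sim\ell(t_0)$ for $\tau\le\tau_1$, while (c) applies for $\tau\ge\tau_1$. Hence
$$t^{2\kappa}\big(\epsilon|\partial\Phi|_k^2+t^{-2}|\Phi|_k^2\big)\lesssim e_k,\qquad|\psi|^2_{k+1}\lesssim t^2e_k\ \text{ for bounded }y. \tag{5.4}$$
The second bound uses $t^{-1}|\varphi|_1\lesssim|a|+q+\nu|\partial\varphi|$ and $\nu^2\le\epsilon$.

**Lemma 5.3.** *Given $\mu>0$, one can choose $\lambda$ so that, for small $\eta$ and $1\le|I|=k\le N$,*
$$T\ell\langle y\rangle^2(w_It^\kappa\Box_g\phi_I)^2\le C_0w_I^2e[\phi_I]+(\mu+Ce^{-\tau})e_k+Ce_{k-1}.$$

*Proof.* By (5.4), a term of $w_I\Box_g\phi_I$ bounded by $b\,(T\langle y\rangle)^{-1}|\partial\Phi|_i$ contributes $O(b^2e_i)$ to the left side.

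Let $f=\partial_t^jZ^K\Phi$. Commuting with $\Box\Phi=-h\,\partial^2\Phi$ expresses $\Box_gf$ as a constant linear combination of terms
$$(\partial_t^{j_1}Z^{K_1}h)\,\partial^2\partial_t^{j_2}Z^{K_2}\Phi,\qquad j_1+j_2=j,\quad|K_1|+|K_2|\le|K|,\quad j_2+|K_2|<k.$$
Those with at most $k$ derivatives on every copy of $\Phi$ contribute $O(e_{k-1})$, by (4.1) and (d). Two kinds remain.

First, for $k\ge2$, all the derivatives may fall on $h$. Up to lower-order terms this gives $-(h'\cdot\partial f)\,\partial^2\Phi$, exactly once. Since $|\partial^2\Phi|\le C_0/(T\langle y\rangle^2)$, it contributes $C_0w_I^2e[\phi_I]$.

Second, we may have $j_2+|K_2|=k-1$. In $D^L$ and $D^R$, Lemma 2.2 and (3.4) give $|h|_1\lesssim(e^{-\tau/2}+o(1))\epsilon/\langle y\rangle$. These terms therefore contribute $(Ce^{-\tau}+o(1))e_k$.

In $D^C$ we use
$$\partial_\alpha\partial_\beta f'=\partial_\alpha u\,\partial_\beta u\,\partial_t^2f'+O(t^{-1}|\partial f'|_1).$$
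The remainder contributes $O(\nu^2e_k)$. If $j_1=0$, the main term involves $\partial\,\partial_t^{j+1}Z^{K_2}\Phi$ with $|K_2|=|K|-1$. Comparing weights, it contributes $C\lambda^2e_k$ with $C$ independent of $\lambda$. We fix $\lambda$ so that the total of these contributions is at most $\frac\mu2e_k$.

If $j_1=1$, the main term is $-j\,\partial_t\big(g(du,du)\big)\,\partial_tf$. Since $g(du,du)=c^2-(1-v_r)^2$, (4.8) shows that it equals
$$\frac{2j}T\big(\psi_{yy}+O(\nu)\big)\partial_tf.$$
This is not small, but the factor $s^j$ cancels its main part:
$$\Box_g(s^jf)=s^j\Big(\Box_gf-\frac{2j}TUf+O(t^{-2})f\Big).$$
As $\psi_{yy}-1=O(e^{-\tau/2})+o(1)$, what is left contributes $(Ce^{-\tau}+o(1))e_k$. ∎

### 5.3. The higher-order boundary conditions

**Lemma 5.4.** *On each shock $a_0\lesssim1/t$, and for $1\le k\le N$*
$$(a_k^{\rm in})^2\lesssim(a_k^{\rm out})^2+\nu^2(e_k^{\rm in}+e_k^{\rm out})+\epsilon(\log t)^2(e_{k-1}^{\rm in}+e_{k-1}^{\rm out}).$$

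*Proof.* The first claim follows from (4.1). For the second, work on one side of the shock, and call an expression *negligible* if it is $O(\nu|\psi|_{k+1}+\ell|\psi_u|_{k-1})$.

For $|I|\le k$ let $\mathcal A_I$ be the operator $\psi\mapsto w_It^\kappa\phi_I$. Since $u/t=O(\nu)$ here, the identities of Section 2.2 give
$$\mathcal A_I=\mathcal A^0+\mathcal A^1\partial_y+\nu\mathcal A^2.$$
The operator $\mathcal A^0$ is a polynomial in $t\partial_+$ and $\Omega$ whose coefficients depend only on $\omega$, and it vanishes if $j\ge1$. The operators $\mathcal A^1$ and $\mathcal A^2$ have orders at most $k-1$ and $k$ in the frame, with symbol coefficients.

Now $\mathcal A^0$ commutes with $t\partial_+$ and $\partial_u$. Thus $[\mathcal A_I,t\partial_+]\psi$ and $\ell[\mathcal A_I,\partial_u]\psi$ are negligible. Since $t^{1-\kappa}|\psi_u|_{n-1}\lesssim\ell$, the Leibniz rule gives
$$\mathcal A_IB=t(\partial_++t^{-\kappa}\psi_u\partial_u)\mathcal A_I\psi+\text{negligible}.$$
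By (4.8), replacing $\partial_++t^{-\kappa}\psi_u\partial_u$ with $U+c\partial_r$ makes a negligible error. The term where this field falls on $w_I$ occurs only for $j\ge1$ and is $O(|\mathcal A_I\psi|)$, so it is negligible too. Therefore
$$t\,w_Ia[\phi_I]=\mathcal A_IB+\text{negligible}.$$

As $\sum_{|I|\le k}|\mathcal A_IB|\sim|B|_k$, the quantities $ta_k$ and $|B|_k$ control each other up to negligible terms. Apply (4.4), then (5.4) and $\nu^2/\epsilon\le\epsilon(\log t)^2$. ∎

### 5.4. Proof of Proposition 5.1

Put
$$\mathbf e=\sum_{|I|\le N}(\log t)^{-4|I|}w_I^2e[\phi_I],$$
and define $\mathbf a^2$ in the same way from $a[\phi_I]^2$. By Lemma 5.4,
$$(\mathbf a^{\rm in})^2\le C(\mathbf a^{\rm out})^2+o(1)\,\epsilon\,(\mathbf e^{\rm in}+\mathbf e^{\rm out})+Ct^{-2}. \tag{5.5}$$
For a large constant $\Lambda$ let
$$\mathcal E(t)=\int_{D^L_t}W\mathbf e\,dx+\Lambda\int_{D^C_t}W\mathbf e\,dx+\Lambda^2\int_{D^R_t}W\mathbf e\,dx.$$

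Apply the divergence theorem in each region. At infinity we truncate along a cone $r=R-2t$, whose flux has a favorable sign, and let $R\to\infty$. The weights $(\log t)^{-4|I|}w_I^2$ are nonincreasing. By (5.3) and (5.5), for $\Lambda$ large and then $\eta$ small, the shocks contribute at most $Ct^{d-3}\le C$.

In Lemma 5.3, take $\mu$ to be the reciprocal of the number of indices $I$. Then (5.2) and $T\ge t$ give
$$\mathcal E'\le\Big(\frac{C_0}t+\frac{Ce^{-\tau}}T\Big)\mathcal E+C.$$
We have $\int e^{-\tau}dt/T\le1$, and $\mathcal E(t_0)\lesssim t_0^d$ by (3.1). Hence $\mathcal E\lesssim t^{C_0}$.

Since $(\log t)^{4N}\lesssim t$, (5.4) bounds the $L^2$ norm of $|\Phi|_N$ by $Ct^{C_0}$. Finally use $H^2\subset L^\infty$: at unit scale within each region for $r\le2t$, and on balls of radius $r/4$ for $r\ge2t$. ∎

## 6. Pointwise estimates and the proof of the bootstrap proposition

### 6.1. Interpolation

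Use the coordinates in (a) when $|u|\le t/2$. Otherwise use Cartesian coordinates rescaled by $t+r$. In the first chart the shocks have bounded slope and are uniformly separated. So from each point of $\overline{D^A}$ there is a cone of segments, of fixed aperture and length, along which $t$ decreases and which stay in $D^A$ until they meet $t=t_0$. Derivatives in these directions control the full jet at the vertex.

Apply the one-dimensional Landau–Kolmogorov inequality to $(t^2+r^2)^{\kappa/2}\Phi$ on each segment, between (4.1) and Proposition 5.1. If the segment meets $t=t_0$, first continue the function by its Taylor polynomial of degree $N-2$, which is bounded by (3.1). We find $(t+r)^\kappa|\Phi|_{n+6}\lesssim t^{6C_0/(n-4)}$.

We now fix $n$ so large that
$$(t+r)^\kappa|\Phi|_{n+6}\lesssim t^\gamma,\qquad\gamma=1/40. \tag{6.1}$$

### 6.2. Estimates away from the shocks

**Lemma 6.1.** *Let $\Theta(t)=\delta(t_0/t)^{1/4}+t^{-1/10}$. Then*
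$$(t+r)^\kappa|\Phi|_{n+2}\lesssim\Theta\Big(\frac{t+r}{|u|}\Big)^{1/2}\ \text{ for }|u|\ge t^{3/4},\qquad|B|_n\lesssim\Theta\ \text{ for }|u|\le t/2. \tag{6.2}$$

*Proof.* Let $f=Z^K\Phi$ with $|K|\le n+4$, and let $\|\cdot\|$ be the $L^2$ norm on $\{|u|\ge t^{3/4}\}$. By (6.1), $|\Box f|\lesssim t^\gamma(t+r)^{-2\kappa}|u|^{-3}$ there. Hence
$$\|(t+r)\Box f\|\lesssim t^{-11/8+\gamma}. \tag{6.3}$$

Put $\underline u=t+r$, $f_+=\underline u\,\partial_+f+2\kappa f$ and $f_-=u\,\partial_-f+2\kappa f$. A direct computation gives
$$\begin{aligned}\partial_-f_+&=\underline u\,(r^{-2}\Delta_\omega f-\Box f)+\tfrac\kappa r(f_+-f_-),\\ \partial_+f_-&=u\,(r^{-2}\Delta_\omega f-\Box f)+\tfrac\kappa r(f_+-f_-).\end{aligned}$$
Multiplying by $2r^{2\kappa}f_\pm$ and integrating over the sphere yields the conformal identity
$$\partial_-\mathfrak p+\partial_+\mathfrak q=-2\int r^{2\kappa}(\underline uf_++uf_-)\Box f\,d\omega,$$
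where
$$\mathfrak p=\int r^{2\kappa}\big(f_+^2+u^2|\nabla^\top f|^2\big)d\omega,\qquad\mathfrak q=\int r^{2\kappa}\big(f_-^2+\underline u^2|\nabla^\top f|^2\big)d\omega.$$
Let $\mathcal C=\int_{|u|\ge t^{3/4}}(\mathfrak p+\mathfrak q)\,dr$. Truncating at infinity as before, and using (6.1) and (6.3), we get
$$\mathcal C'\le2\mathfrak p|_{u=t^{3/4}}-2\mathfrak p|_{u=-t^{3/4}}+Ct^{-1/4+2\gamma}+Ct^{-11/8+\gamma}\mathcal C^{1/2}.$$

The two boundary terms nearly cancel. Indeed, $r^\kappa f$ is a sum of terms $b(u/t,\omega)(u\partial_u)^i(t\partial_+)^j\Omega^J\psi$ with $b$ smooth. At $|u|=t^{3/4}$ the quadratic part of $B$ is $O(t^{-1+\gamma})$, together with the derivatives that occur. Hence, at these points,
$$r^\kappa f_+=2\sum b(0,\omega)(u\partial_u)^i(t\partial_+)^j\Omega^JB+O(t^{-1/4+\gamma}).$$
The terms with $i\ge1$ are $O(t^{-1/4+\gamma})$ by (4.3). Those with $i=0$ agree at the two points up to $O(t^{-1/4+\gamma})$, by integrating (4.3) and using (4.4). The values of $\mathfrak p$ therefore differ by $O(t^{-1/4+2\gamma})$, and with (3.1) we get
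$$\mathcal C\lesssim\delta^2t_0+t^{4/5}.$$

Next, $f_++f_-=2(Sf+2\kappa f)$, so
$$\partial_t(f^2)+\operatorname{div}\Big(\frac xtf^2\Big)=\frac1tf(f_++f_-)-\frac{d-2}tf^2.$$
On the boundary, $r/t$ differs from the boundary speed by $O(t^{-1/4})$. Thus
$$\frac d{dt}\|f\|^2\lesssim t^{-1}\mathcal C^{1/2}\|f\|+t^{-1/5},$$
and so
$$\|f\|\lesssim\delta t_0^{1/2}\big(1+\log(t/t_0)\big)+t^{2/5}\lesssim t^{1/2}\Theta.$$
By (c), Sobolev embedding in the charts of Section 6.1 gives the first bound in (6.2). Inserting this bound and (6.1) into (4.5) gives the second. ∎

### 6.3. Proof of Proposition 3.3

For $|u|\ge t/2$ the required bound is contained in (6.2). For $|u|\le t/2$ let $\chi=\psi-\Psi^A$ in $D^A$. Then
$$\chi_\tau+(\Psi^A_y-\tfrac y2)\chi_y+\tfrac12\chi_y^2=f,\qquad f=\frac TtB-\mathcal R, \tag{6.4}$$
where $\mathcal R$ is the left side of (2.3) for the extension $\Psi^A$.

The residual $\mathcal R$ vanishes for $\tau\ge\tau_1$ and on the reference region. Since $D^A$ lies within $\eta^{1/2}$ of that region, $|\mathcal R|_n\lesssim\eta$. By (6.2),
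$$\frac tT|f|_n\lesssim\eta,\qquad\int\sup_{y,\omega}|f|_n\,d\tau\lesssim\eta+\int\Theta\,\frac{dt}t\lesssim\eta. \tag{6.5}$$
By Lemma 4.2, a backward integral curve of $\mathcal L$ stays in $D^A$ until it reaches $t=t_0$ or $|u|=t/2$. At either endpoint $|\chi|_n\lesssim\eta$.

*The regions $D^L$ and $D^R$.* Commute (6.4) with $\langle y\rangle\partial_y$ and $\Omega$, noting that $[y\partial_y,\langle y\rangle\partial_y]=-\langle y\rangle^{-1}\partial_y$. The sum $V$ of the moduli of these derivatives of $\chi$, of orders $0$ to $n$, satisfies
$$\mathcal LV\lesssim\langle y\rangle^{-2}V+|f|_n.$$
For $\tau\ge\tau_1$ we have $|y|\ge c_*$ and $\psi_y=o(1)$, so $\mathcal L|y|\le-|y|/4$. Thus along each integral curve
$$\int\langle y\rangle^{-2}d\tau\lesssim1. \tag{6.6}$$
Grönwall's inequality gives $V\lesssim\eta$.

*The region $D^C$.* Let $V=\sum|\partial_y^j\Omega^J\chi|$, summed over $j\ge1$ and $j+|J|\le n$. By Lemma 2.2, for all $j\ge0$ with $j+|J|\le n$,
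$$\big|(\mathcal L+\tfrac j2)\partial_y^j\Omega^J\chi\big|\lesssim(e^{-\tau/2}+\eta^{1/2})V+|f|_n.$$
Hence $\mathcal LV\le(-\frac14+Ce^{-\tau/2})V+C|f|_n$. Along each integral curve this gives $V+\int V\,d\tau\lesssim\eta$. The case $j=0$ then gives $|\Omega^J\chi|\lesssim\eta$.

*Time derivatives and the shocks.* Rewrite (6.4) as
$$t\partial_+\chi=\frac tT\big(f-\Psi_y^A\chi_y-\tfrac12\chi_y^2\big).$$
Induction on the number of factors $t\partial_+$, with (6.5), gives $|\chi|_n\lesssim\eta$.

Finally, $[\psi]=0$ implies $|\Psi^{\rm in}-\Psi^{\rm out}|\lesssim\eta$ at $y=y_A$. By Lemma 2.2, $|y_A-\bar y_A|\lesssim\eta$. ∎

## 7. The asymptotic behavior of the shocks

From now on $t$ is large and constants may depend on the solution. Put $b=1/50$, and recall that $n\ge400$.

Let $E$ be the forward fundamental solution of $-\Box$. It is a positive measure of mass $t$ at time $t$. For $d=2$ it equals $(2\pi)^{-1}(t^2-r^2)^{-1/2}\mathbf 1_{r<t}$.

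### 7.1. The tail of the wave

**Lemma 7.1.** *For $\frac12t^{1-b}\le|u|\le\frac34t$,*
$$\psi=-\mathfrak gM\sqrt r\,E+O(t^{-3/5})\quad(d=2),\qquad|\psi|\lesssim\frac1{|u|\sqrt{\log|u|}}\quad(d=3).$$

*Proof.* By (1.2), equation (1.1) holds in distributions. Extend $\Phi$ and $Q$ by zero to $t<t_0$, and let $\delta_{t_0}=\delta(t-t_0)$. Then
$$\Phi=E*\big(-(\rho-1)\delta_{t_0}+\partial_t(\Phi\,\delta_{t_0})+\partial_\alpha Q^\alpha\big). \tag{7.1}$$

Let $\operatorname{Av}$ denote the average around the given point against a smooth spacetime kernel of radius $t^{1-2b}$, with integral one and vanishing moments of orders $1$ to $n-1$. By (4.1), $\Phi-\operatorname{Av}\Phi=O(t^{-bn})$. The same holds for $E$ when $d=2$. If $f$ has mass $O(t^p)$ on each nearby time slice, then
$$|\operatorname{Av}\partial^jf|\lesssim t^{p-(d+j)(1-2b)}. \tag{7.2}$$

*The case $d=2$.* The measure $(\rho-1)\delta_{t_0}-M\delta_{(0,0)}$ has total mass zero and a finite first moment. It is therefore the spacetime divergence of a finite measure supported in $0\le t\le t_0$. Also $\|Q(t)\|_{L^1}\lesssim\ell^{-1}\lesssim t^{-1/4}$.

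So $\Phi+ME$ is a sum of first derivatives of measures of mass $O(t^{7/4})$ on time slices. By (7.2), $|\Phi+ME|\lesssim t^{-5/4+6b}$, which suffices.

*The case $d=3$.* By Kirchhoff's formula and (3.1), the data terms in (7.1) contribute $O(t^{-1}|u|^{-3})$. Put
$$k^\alpha(t,\omega)=\int_{|u|\le t/2}Q^\alpha r^2\,dr,$$
and let $\Sigma^\alpha$ be the measure $k^\alpha\,d\omega\,dt$ on the cone $r=t$. We have
$$\int_{|u|\ge t/2}|Q|\,dx\lesssim t^{-1},\qquad\int_{|u|\le t/2}|u||Q|\,dx\lesssim\log t.$$
Thus on each time slice $Q-\Sigma$ is a measure of mass $O(1/t)$ plus the divergence of a measure of mass $O(\log t)$. By (7.2), it contributes $O(t^{-5/2})$ to $\operatorname{Av}\Phi$.

It remains to bound $\partial(E*\Sigma)$ near the given point. We claim that
$$|k|\lesssim s^{-1/2},\qquad|t\partial_tk|\lesssim s^{-3/2}. \tag{7.3}$$
Indeed, $r^2Q^\alpha$ is a function of $\omega$ times $\psi_u^2$, plus a remainder that is $O(1/(t\ell\langle y\rangle))$ in $|\cdot|_1$. This gives the first bound. For the second we use
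$$t\partial_+\psi_u=\partial_uB-\psi_u\psi_{uu}=O\big(t^{-1}+(\ell\langle y\rangle)^{-3}\big).$$
The motion of the shocks adds $O(t\epsilon\ell^{-2})=O(s^{-3/2})$, and that of the endpoints adds $O(1/t)$.

Now $E*\Sigma=0$ for $u<0$. For $u>2t_0$,
$$E*\Sigma=\frac1{4\pi}\int\frac{k(t',\omega')}{t-x\cdot\omega'}\,d\omega',\qquad t'=\frac{t^2-r^2}{2(t-x\cdot\omega')}\ge\frac u2.$$
We have $\int(t-x\cdot\omega')^{-2}d\omega'=4\pi/(t^2-r^2)$ and $|\partial\log t'|\lesssim1/u$. Moreover, the image of $d\omega'/(t-x\cdot\omega')$ under $\omega'\mapsto t'$ is $2\pi\,dt'/(rt')$. By (7.3),
$$|\partial(E*\Sigma)|\lesssim\frac1{tu}\Big(\frac1{\sqrt{\log u}}+\int_{u/2}^\infty\frac{dt'}{t'(\log t')^{3/2}}\Big)\lesssim\frac1{tu\sqrt{\log u}}.\qquad∎$$

**Lemma 7.2.** *Let $p_*=(1-b/2)\kappa$. For $|u|\le t/2$ we have $|B|_1\lesssim t^{-p_*}$, and $|\psi|_3\lesssim|u|^{-p_*}$ in $D^L\cup D^R$. On the shocks,*
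$$\begin{aligned}\psi&=-\frac{\mathfrak gM}{2\pi\sqrt{2|u|}}\mathbf 1_{u>0}+O(|u|^{-\frac12-\frac1{200}})&&(d=2),\\ \psi&=O\big(|u|^{-1}(\log|u|)^{-1/2}\big)&&(d=3).\end{aligned} \tag{7.4}$$

*Proof.* Suppose $|B|_1\lesssim t^{-p}$. This holds for $p=1/10$ by (6.2). Put $p_1=\min(\kappa,p/(1-b))$. From (4.2),
$$\begin{aligned}\mathcal L\log|u|&=y^{-2}\,u\psi_u,\\ \mathcal L(u\psi_u)&=y^{-2}(u\psi_u)^2+\tfrac Tt\,u\,\partial_uB,\\ \mathcal L\psi&=\tfrac12y^{-2}(u\psi_u)^2+\tfrac TtB.\end{aligned}$$

Follow $\mathcal L$ backward from a point of $\overline{D^L}\cup\overline{D^R}$ with $|u|\le t^{1-b}$. By (6.6), $|u|$ changes by a bounded factor. So the curve meets $|u|=t^{1-b}$ at a time comparable to $|u|^{1/(1-b)}$. There, Lemma 7.1 and interpolation with (4.1) give $|\psi|\lesssim|u|^{-\kappa}$ and $|u\psi_u|\lesssim|u|^{-3\kappa/4}$.

Integrating the three equations gives $|u\psi_u|\lesssim|u|^{-3p_1/4}$ along the curve. It also gives the following bounds for the total changes of $\log|u|$ and $\psi$:
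$$|\Delta\log|u||\lesssim|u|^{-3p_1/4},\qquad|\Delta\psi|\lesssim|u|^{-3p_1/2}+|u|^{-p/(1-b)}. \tag{7.5}$$

Thus $|\psi|\lesssim|u|^{-p_1}$ in $D^L\cup D^R$ for $|u|\le3t/4$. Since $3/n\le b/2$, interpolation gives $|\psi|_3\lesssim|u|^{-(1-b/2)p_1}$ for $|u|\le t/2$. By (4.5) and $\nu\lesssim t^{-p_*}$, we may replace $p$ with $(1-b/2)p_1$.

After finitely many steps $p=p_*$ and $p_1=\kappa$. Then $p/(1-b)=\frac{99}{98}\kappa$, so (7.5) and Lemma 7.1 give (7.4). ∎

### 7.2. Proof of Theorem 3.2

In $D^C$ put $\zeta=\psi_y-y$. Differentiating (4.2) gives
$$\mathcal L\zeta+\tfrac12\zeta=\frac TtB_y,\qquad\mathcal L\zeta_y+(1+\zeta_y)\zeta_y=\frac TtB_{yy}.$$
By (4.3), both right sides are $O(\nu T/t)=O(s^{-3/2})$. For large $t$ we have $|\zeta_y|\le1/4$ by (3.2). The second equation then gives $\zeta_y=O(s^{-3/4})$ and, used once more, $\zeta_y=O(s^{-1})$.

With the first equation, it follows that $\partial_\tau(\ell\zeta)$ and $\partial_y(\ell\zeta)$ are $O(s^{-1/2})$. Hence $\ell\zeta=r_*(\omega)+O(s^{-1/2})$ for a continuous function $r_*$. In other words,
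$$\psi_u=\frac{u+r_*}s+O(s^{-3/2}). \tag{7.6}$$

The function $(u+r_*)^2/(2s)$ solves (2.3). Its difference from $\psi$ has $y$-derivative $O(s^{-1})$. By (4.2) and Lemma 7.2, the $\tau$-derivative of this difference is $O(s^{-99/100})$. Therefore
$$\psi=\frac{(u+r_*)^2}{2s}-m(\omega)+O(s^{-99/100})\quad\text{in }D^C.$$
By (3.2) and Lemma 2.2, $|m-m_F|\le C\eta$, so $m>0$.

On the shocks $\psi$ is continuous and given by (7.4). Solving for $u$ gives
$$u=-r_*\pm\Big(\sqrt{2ms}+\sqrt{\frac s{2m}}\;\psi\Big)+O\big(s^{-49/100}+\sqrt s\,\psi^2\big),$$
with the upper sign on the inner shock. Substituting (7.4), with $s=\log t+O(1)$ for $d=3$ and $s=2\sqrt t$ for $d=2$, gives (1.4) and (1.5).

Finally, $v=-\mathfrak g^{-1}t^{-\kappa}\psi_u\,\omega+O(t^{-\kappa-1})$ for $|u|\le t/2$, and $v=O(t^{-\kappa-1})$ elsewhere. So (3.3) follows from (7.6) and Lemma 7.2. ∎

## Appendix A. Construction of the initial data

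**Proposition A.1.** *Given a two-shock profile $F$ and an integer $N$, for all large $t_0$ there are compactly supported shock front data satisfying (3.1) with $\delta=Ct_0^{-1/2}$.*

*Proof.* **Step 1: an approximate solution.** Let $b=1/(4N+4)$ and $\Upsilon=t_0^{1-b}$. We work on $|u|\le2\Upsilon$ with formal power series in $\log(t/t_0)$, whose coefficients are smooth on the three closed pieces of $F$. Write $\|f\|_k$ for the supremum of $|f|_k$ at $t=t_0$.

Start from $\psi_0=\Psi$. Given $\psi_i$, define $B_{i+1}$ by
$$\partial_uB_{i+1}=t^{-1}\mathcal F[\psi_i],\qquad[B_{i+1}]=\nu\mathcal G[\psi_i]\ \text{ on the formal shocks of }\psi_i,$$
with $B_{i+1}=0$ for large negative $y$. Let $\psi_{i+1}$ be the formal solution of (4.2) with $B=B_{i+1}$ and initial value $F$. Each coefficient depends smoothly on finitely many derivatives of the previous iterate and their integrals in $u$.

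Since $\mathcal F[\Psi]$ is supported where $y$ is bounded, $\|\psi_1-\psi_0\|_k\le C_k\nu$. Each later step gains a factor $\Upsilon/t_0$ from the integration and a factor $\nu$ from the jumps. Thus
$$\|\psi_{i+1}-\psi_i\|_k\le C_{i,k}\,\nu\,t_0^{-bi}.$$
So $\psi_i=\Psi+O(\nu)$ satisfies (4.6) and (4.7) with errors $O(t_0^{-bi})$, in every $\|\cdot\|_k$.

**Step 2: truncation.** Fix a large $i$. Multiply the Cauchy data of $\mathfrak g^{-1}r^{-\kappa}\psi_i$ by a cutoff in $u/\Upsilon$ that equals one for $|u|\le\Upsilon$ and is supported in $|u|<2\Upsilon$. Compute the time derivatives from (1.1).

For $|u|\le\Upsilon$, the resulting $k$-jets differ from the approximate ones by $O(t_0^{C_k-bi})$, with $C_k$ independent of $i$. For $|u|\ge\Upsilon$, the equation gives $|\partial^k\Phi|\lesssim\nu t_0^{-\kappa}\Upsilon^{-k}$. There
$$t_0^\kappa|\Phi|_{N+1}\lesssim\nu\,t_0^{b(N+1)}\lesssim t_0^{-1/2}.$$
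Thus (3.1) holds. Also, the $k$-th time derivative $G_k$ of $G$ along each formal shock is $O(t_0^{C-bi})$, together with any fixed number of angular derivatives. Here $C$ is independent of $i$.

**Step 3: exact compatibility.** The derivative of $G$ with respect to $\partial\Phi^{\rm in}$ is the vector
$$V=-2[\partial_t\Phi]\,(\partial_++o(1)),\qquad|[\partial_t\Phi]|\sim\epsilon.$$
Let $\xi=r-r_A(t_0,\omega)$ and $t'=t-t_0$. For $k=0,1,\dots$ in turn, we add $p_k(\omega)\xi^k/k!$, cut off near the shock, to $\partial_t\Phi^{\rm in}$.

For $k=0$, the implicit function theorem gives $p_0$ with $G_0=0$. For $k\ge1$, the addition leaves the $k$-jet of $\Phi$ on the shock unchanged, and hence also $G_0,\dots,G_{k-1}$. By (1.1), it changes the $(k+1)$-jet by that of
$$\frac{p_k}{(k+1)!}\,\frac{(\xi-\lambda_-t')^{k+1}-(\xi-\lambda_+t')^{k+1}}{\lambda_+-\lambda_-},$$
where $\lambda_\pm=\pm1+o(1)$ are the characteristic speeds in the variable $\xi$.

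Apply $V(\partial_t+\partial_tr_A\,\partial_\xi)^k$, where $\partial_tr_A=1+o(1)$. We find that $G_k$ changes by $p_k$ times a factor of modulus $\gtrsim\epsilon$. So we can choose $p_k$ to make $G_k=0$.

For $i$ large, the corrections with $k\le N+1$ are smaller in $C^{N+1}$ than any prescribed power of $t_0^{-1}$. By Borel's lemma, the remaining ones can be summed to a smooth function of arbitrarily small $C^{N+1}$ norm. Thus (3.1) persists. ∎
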